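\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\lieh}{\mathfrak{h}}
\newcommand{\liem}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title[Higgs bundles, the Euler class and Chern's conjecture]
{Higgs bundles, the Euler class\\ and Chern's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
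With Chern's conjecture on affine manifolds in view, we use Higgs bundles to
study the Euler number $e(V)$ of a flat real vector bundle of rank $2n$ over a
complex projective manifold $X$ of dimension $n$. We show that if $e(V)\neq0$,
then up to deformation and finite cover $V$ is a variation of Hodge structure
of weight one whose Higgs field has non-zero resultant. From this we derive the
sharp Milnor--Wood inequality $|e(V)|\leq 2^{-n}|\chi(X)|$ for several classes
of manifolds, among them all surfaces and all manifolds with nef cotangent
bundle. Finally, we prove Chern's conjecture, allowing connections with
torsion, for compact complex surfaces, for compact K\"ahler manifolds of
non-positive curvature, and for projective manifolds which are not of general
type.
\end{abstract}

\maketitle

\section{Introduction}

A flat connection on a real vector bundle kills its real Pontryagin classes. It
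need not kill the Euler class, because it need not preserve a metric. Chern's
conjecture asserts that, nevertheless, a closed manifold with a flat
torsion-free connection on its tangent bundle has zero Euler characteristic.
This is known for surfaces, for complete connections \cite{KS75}, for amenable
fundamental groups \cite{HT75} and in the presence of a parallel volume form
\cite{Kli17}. If torsion is allowed there are counterexamples in every even
dimension from four on \cite{Smi77}, but the statement is still expected for
aspherical manifolds. This is the generalized Chern conjecture of \cite{BG11}.
Its model is Milnor's inequality $|e(V)|\leq\frac12|\chi(\Sigma)|$ for a flat
plane bundle over a surface $\Sigma$ of positive genus \cite{Mil58}.

In higher dimension the Euler number of a flat bundle is bounded by a multiple
of the simplicial volume \cite{Sul76,Gro82,BM12}, a quantity which is rarely
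known. Bucher and Gelander \cite{BG11} obtained the sharp inequality
$|e(V)|\leq2^{-n}|\chi(X)|$, and hence the generalized conjecture, for
manifolds locally isometric to a product of $n$ hyperbolic planes. As far as we
know, neither statement was available for non-positively curved K\"ahler
manifolds in general, or for complex surfaces. In this paper we prove that the
same inequality holds far beyond the locally symmetric case.

To fix terminology, a projective manifold is a connected smooth complex
projective variety. A flat oriented bundle of rank $2n$ over $X$ is the real
vector bundle $V$ defined by a representation $\pi_1(X)\to\GL^+(2n,\R)$. When
$\dim_\C X=n$, its Euler class is an integer $e(V)$. We write $\chi(X)$ for the
topological Euler characteristic, $\Omega_X$ for the holomorphic cotangent
bundle and $K$ for the canonical bundle. Our main result is the following.

\begin{theorem}[Milnor--Wood inequality]\label{th:MW}
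Let $X$ be a projective manifold of dimension $n$ which satisfies one of these
conditions:
\begin{enumerate}
\item[(a)] $X$ has a finite morphism to a projective manifold with nef
cotangent bundle;
\item[(b)] $X$ carries a polarized complex variation of Hodge structure whose
period map has discrete fibres;
\item[(c)] $X$ has Picard number one;
\item[(d)] $n=2$;
\item[(e)] $X$ is not of general type.
\end{enumerate}
Then every flat oriented bundle $V$ of rank $2n$ over $X$ satisfies
$$|e(V)|\leq 2^{-n}\,|\chi(X)|.$$
\end{theorem}

Condition (a) holds when $\Omega_X$ is nef, so in particular for projective
manifolds of non-positive bisectional curvature, such as compact quotients of
bounded symmetric domains. It also holds for branched covers of these, and when
the Albanese map is finite. The constant is attained in every dimension by
products of curves. Some hypothesis is necessary: blowing up points on a
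product of three curves of genus at least two brings $\chi$ to zero and leaves
$e(V)$ unchanged.

\begin{theorem}[Chern's conjecture]\label{th:chern}
Let $M$ be a closed smooth manifold which is homotopy equivalent to one of the
following:
\begin{enumerate}
\item a compact complex surface;
\item a compact K\"ahler manifold with nef cotangent bundle, for instance one
of non-positive sectional or bisectional curvature;
\item a projective manifold as in Theorem \ref{th:MW}.
\end{enumerate}
If $TM$ has a flat connection, with or without torsion, then $\chi(M)=0$.
\end{theorem}

We do not prove Chern's conjecture in general. Among projective manifolds, our
method leaves out those of general type and dimension at least three which
satisfy none of (a), (b), (c).

The starting point is an idea of Biquard, Garc\'ia-Prada and Rubio
\cite{BGR17}. For a group of tube type, the Higgs field on a curve takes values
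in a Jordan algebra, and the determinant of this algebra transforms by the
Toledo character. Evaluated on the Higgs field, the determinant gives a section
of a line bundle. The bound on the Toledo invariant comes from the fact that
this section, taken on a suitable subalgebra, is not zero. In dimension $n$, a
Higgs field for $\Sp(2n,\R)$ is at each point a system of $n$ quadrics in $n$
variables. We replace the determinant by the resultant of this system, which
transforms by a power of the same character. The heart of the paper is that a
non-zero Euler number forces us into the symplectic case and forces the
resultant to be non-zero.

\begin{theorem}\label{th:structure}
Let $V$ be a flat oriented bundle of rank $2n$ over a projective manifold $X$
of dimension $n$, with $e(V)\neq0$. After a finite \'etale cover, $V$ is
isomorphic as a real vector bundle to a polarized real variation of Hodge
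structure of weight one, with Hodge bundle $F$ and Higgs field $\varphi$, such
that:
\begin{enumerate}
\item the algebraic monodromy group is a product $\prod\Sp(2n_i,\C)$, with
$\sum n_i=n$;
\item $\Res(\varphi)$ is a non-zero section of
$K^{2^{n-1}}\otimes(\det F)^{-2^n}$.
\end{enumerate}
In particular, $X$ is of general type.
\end{theorem}

The constant $2^n$ in Theorem \ref{th:MW} is then the B\'ezout number of $n$
quadrics.

Several other ideas come from earlier work. Deformation to a variation of Hodge
structure was used in \cite{GT11} to bound a characteristic class of degree
four. Invariant polynomials on tangent spaces of subvarieties of locally
symmetric varieties appear in \cite{EM04}. The Arakelov and Milnor--Wood
inequalities of \cite{VZ07,KM10,CGT26} bound the degree of $F$, rather than its
top Chern class. Further sources are given where they are used.

The paper is organized as follows. Section \ref{sec:alg} collects the algebraic
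tools. In Section \ref{sec:higgs} we reduce the study of the Euler number to
variations of Hodge structure of weight one. In Section \ref{sec:res} we show
that the resultant does not vanish and prove Theorem \ref{th:structure}.
Section \ref{sec:MW} is devoted to the Milnor--Wood inequality, and Section
\ref{sec:chern} to Chern's conjecture.

\section{Symplectic groups, the resultant and cones}\label{sec:alg}

\subsection{The Toledo character and the resultant}

For $\Sp(2n,\R)$, the complexified maximal compact subgroup is $\GL(F)$ with
$\dim F=n$, and the Jordan algebra $\liem^+$ is the space $S^2F^*$ of quadratic
forms on $F$. The determinant of a quadratic form lies in $(\det F)^{-2}$. This
is the Toledo character of \cite{BGR17}.

Let $T$ be a vector space and $\varphi:T\to S^2F^*$ a linear map. We associate
to $\varphi$ the quadratic map
\begin{equation}\label{eq:q}
q:F\longrightarrow T^*,\qquad q(v)(u)=\varphi_u(v,v).
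\end{equation}

\begin{definition}
We say that $\varphi$ is \textbf{regular} if $q(v)\neq0$ for all $v\neq0$. We
say that $\varphi$ is \textbf{non-degenerate} if, for some $v\in F$, the map
$T\to F^*$, $u\mapsto\varphi_u(v,\cdot)$, is surjective.
\end{definition}

If $\dim T=n$, the resultant of the $n$ components of $q$ is a polynomial of
degree $n2^{n-1}$ in $\varphi$, invariant under the special linear groups of
$T$ and $F$ \cite[Chapter 13]{GKZ94}. It is thus an element
\begin{equation}\label{eq:res}
\Res(\varphi)\in(\det T^*)^{2^{n-1}}\otimes(\det F)^{-2^n},
\end{equation}
which is non-zero exactly when $\varphi$ is regular. For $n=1$ it is the Jordan
determinant. For $n=2$ it is, up to a constant, the discriminant of the binary
form $u\mapsto\det\varphi_u$.

Non-degeneracy does not imply regularity pointwise, as the pencil spanned by
$v_1^2$ and $v_1v_2$ shows. We will see that the implication does hold at the
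general point of a projective manifold.

\subsection{Representations without invariants}

The following lemma is known (compare \cite{Kno07}). We include the short
proof.

\begin{lemma}\label{lem:inv}
Let $G\subset\GL(U)$ be a connected complex reductive group. Assume that $U$ is
self-dual and has no non-constant invariant polynomial. Then
$U=\bigoplus U_i$ and $G=\prod\Sp(U_i)$.
\end{lemma}

\begin{proof}
Invariants separate closed orbits, so the only closed orbit is $\{0\}$. Fix a
Hermitian product invariant under a maximal compact subgroup, and a compatible
maximal torus. By the Kempf--Ness theorem \cite{KN79}, a vector $u$ with
$\langle\xi u,u\rangle=0$ for all $\xi\in\lieg$ has a closed orbit. So there is
no such $u\neq0$.

Let $\lambda$ be the highest weight of an irreducible summand $U_i$. It is
non-zero, since there is no fixed vector. By self-duality, $-\lambda$ is a
weight of $U$. If $2\lambda$ were not a root, the sum of two unit vectors of
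weights $\lambda$ and $-\lambda$ would satisfy the condition above. Hence
$2\lambda$ is a root. The only roots which are twice a weight are the long
roots of the simple factors of type $C_k$, $k\geq1$. Therefore $U_i$ is the
standard representation of such a factor, and the rest of $\lieg$ acts
trivially on it. No factor occurs twice, since the symplectic pairing of the
two copies would be an invariant. As $U$ is faithful, the result follows.
\end{proof}

\subsection{Cones in vector bundles}

Let $A$ be a vector bundle over an irreducible projective variety $Y$. For a
cycle $C$ of dimension $\rk A$ in the total space of $A$, let $z(C,A)$ be its
intersection number with the zero section. This depends only on the rational
equivalence class of $C$. A \textbf{cone} is a closed subvariety stable under
scaling in the fibres. We use the theorem of Fulton and Lazarsfeld
(\cite{FL83}, \cite[\S8.2]{Laz04}):
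\begin{equation}\label{eq:FL}
z(C,A)\geq0\quad\text{if $A$ is nef and $C$ is a cone of dimension $\rk A$.}
\end{equation}
In particular $c_{\dim Y}(A)\geq0$ if $A$ is nef of rank $\dim Y$.

\begin{lemma}\label{lem:cones}
Let $\dim Y=n$, let $B$ be a vector bundle of rank $n$, and let
$\sigma:A\to B$ be a morphism over $Y$ which is homogeneous of degree $d\geq1$
on the fibres. Let $Z\subset A$ be its zero scheme.
\begin{enumerate}
\item If $\dim Z\leq\rk A$, then $Z$ has pure dimension $\rk A$ and
$c_n(B)=z([Z],A)$.
\item Assume that $A$ is nef of rank $n$ and that $Z$ meets the general fibre
only at the origin. If $B$ is nef, or if $\dim Z\leq n$, then
$c_n(B)\geq d^n\,c_n(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
View $\sigma$ as a section of the pull-back of $B$ to the total space of $A$.
The graph of $t\sigma$ in $A\oplus B$ tends to $A\oplus0$ as $t\to0$, and to
the normal cone $C$ of $Z$ as $t\to\infty$ \cite[Remark 5.1.1]{Ful98}. Hence
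$$c_n(B)=z(A\oplus0,A\oplus B)=z([C],A\oplus B).$$
Locally $Z$ is cut out by $n$ equations, so all its components have dimension
at least $\rk A$. Where $Z$ has exactly this dimension, the equations form a
regular sequence and $C$ is the whole of $B|_Z$. This proves (1).

In (2), the zero section is a component of $Z$, and its multiplicity is $d^n$
by B\'ezout's theorem. If $\dim Z\leq n$, we apply \eqref{eq:FL} to the other
components of $Z$, which are cones, and use (1). In general,
$[C]=d^n[0\oplus B]+C'$ with $C'$ effective, and
$z(0\oplus B,A\oplus B)=c_n(A)$. The scheme $C$ is stable under
$(a,b)\mapsto(a,tb)$ and under $(a,b)\mapsto(ta,t^db)$, so its components are
cones in $A\oplus B$. If $B$ is nef, then \eqref{eq:FL} applies to them.
\end{proof}

\section{Higgs bundles and the Euler class}\label{sec:higgs}

In this section $X$ is a projective manifold, and characteristic classes are
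taken with real coefficients.

\subsection{Basic definitions}

Let $\V=\bigoplus H^p$ be a polarized complex variation of Hodge structure on
$X$, with flat connection $\nabla$ and Hodge filtration $F^p$. Its Higgs bundle
is $(E,\varphi)$, where $E=\bigoplus F^p/F^{p+1}$ and $\varphi$ is induced by
$\nabla$. We have $[\varphi_u,\varphi_{u'}]=0$ for all tangent vectors $u,u'$.
The Higgs field is the derivative of the period map, and $(E,\varphi)$ depends
only on the local system \cite{Sim92}. We need two facts from
\cite[1.11--1.13]{Del87}.
\begin{itemize}
\item The Hodge components of a global flat section are flat. This is the
theorem of the fixed part.
\item The local system $\V$ is semisimple. Each irreducible summand underlies a
polarized complex variation, whose grading is unique up to a shift.
\end{itemize}

By Griffiths' formula, the curvature $\Theta$ of the Hodge metric on $E$
satisfies
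\begin{equation}\label{eq:curv}
\langle\Theta(u,\bar u)s,s\rangle=|\varphi_us|^2-|\varphi_u^*s|^2 .
\end{equation}
This has two consequences. First, a holomorphic subbundle of $E$ killed by
$\varphi$ has semi-negative curvature, so its dual is nef (see \cite{Zuo00}).
Second, the line bundle $\Lambda=\bigotimes_p\det F^p$ has curvature form
$u\mapsto|\varphi_u|^2$. So $\Lambda$ is nef, and for a subvariety $S$ we have
$\Lambda^{\dim S}\cdot S>0$ if and only if $\varphi$ is injective on $TS$ at
the general point of $S$.

A polarized real variation has \textbf{weight one} if its only Hodge types are
$(1,0)$ and $(0,1)$. The polarization is then a flat symplectic form $Q$, and
the Hodge bundle $F=H^{1,0}$ is Lagrangian. We have $E=F\oplus F^*$, and the
Higgs field is a morphism $\varphi:TX\to S^2F^*$. This is a Higgs bundle for a
real symplectic group with $\varphi^-=0$. The bundle $F$ is nef, because
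$\varphi$ kills $F^*$, and we may take $\Lambda=\det F$. The quadratic map
\eqref{eq:q} is now a morphism $q:F\to\Omega_X$. We call $\varphi$
non-degenerate if it is so at some point of $X$.

\subsection{Deformation to a variation of Hodge structure}

The following is the form for real representations of
\cite[Theorem 3]{Sim92}.

\begin{proposition}[Simpson]\label{prop:deform}
A flat real vector bundle $V$ over $X$ is isomorphic, as a real vector bundle,
to a semisimple flat bundle $V_0$ whose complexification underlies a polarized
complex variation of Hodge structure.
\end{proposition}

\begin{proof}
We recall the argument. Let $r=\rk V$. Semisimplification does not change the
vector bundle, so assume that $V$ is semisimple. By \cite{Cor88,Sim92}, $V$
corresponds to a polystable Higgs bundle $(E,\psi)$ with a non-degenerate
symmetric form for which $\psi$ is symmetric. For $t>0$, the pair $(E,t\psi)$
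with the same form corresponds to a semisimple real representation $\rho_t$.
Its vector bundle is a reduction of the same $\OO(r,\C)$-bundle to $\OO(r)$,
and so is isomorphic to $V$.

As $t\to0$, the point $(E,t\psi)$ converges in the moduli space to a fixed
point of the $\C^*$-action. Hence the character of $\rho_t$ converges to that
of a polarized complex variation \cite{Sim92,Sim95}. The map from closed real
orbits to the complex quotient is proper \cite{RS90}. So, after conjugation in
$\GL(r,\R)$, a sequence $\rho_{t_k}$ converges to a semisimple real
representation with this character. Nearby representations define isomorphic
vector bundles.
\end{proof}

\subsection{Reduction to weight one}

\begin{proposition}\label{prop:weight}
Let $\dim X=n$ and let $V$ be a flat oriented bundle of rank $2n$ with
$e(V)\neq0$. Pass to a finite \'etale cover on which the algebraic monodromy
group of $V_0$ is connected. Then $V_0$ underlies a polarized real variation of
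weight one. Its Higgs field is non-degenerate, and $c_n(F)=|e(V)|$.
\end{proposition}

\begin{proof}
Write $V_0$ as a sum of irreducible real local systems $U$. Each
$U_\C$ has a flat non-degenerate Hermitian form, so the determinant of its
monodromy is $\pm1$. By connectedness it is $1$. Thus each $U$ is orientable,
and its Euler class $e(U)$ is non-zero, because $e(V)=\pm\prod e(U)$.

If $U_\C$ were reducible, $U$ would have a flat complex structure. Then $e(U)$
would be the top Chern class of a flat complex bundle, which is zero. So $U_\C$
is irreducible. Its Hodge grading is unique up to a shift and its flat
Hermitian form is unique up to a scalar. It follows that complex conjugation
reverses the grading. So $U$ is a real variation of some weight $w$, polarized
by a flat bilinear form which is symmetric for $w$ even and skew for $w$ odd.

Suppose that $w$ is even, and let $k=\rk U$, which is even as $e(U)\neq0$. Then
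$U_\C$ is a flat $\SO(k,\C)$-bundle. If $U=U_+\oplus U_-$ is an orthogonal
splitting into definite subbundles, then $U_+\oplus iU_-\cong U$ is a reduction
of $U_\C$ to $\SO(k)$. Hence $e(U)$ is a multiple of the Chern--Weil class of
the Pfaffian, which vanishes by flatness. This is a contradiction.

So $w$ is odd, and after a shift the Hodge types are $(p,1-p)$. Then
$U_\C=F^1\oplus\overline{F^1}$. The projection $U\to U_\C/F^1$ is a real
isomorphism, so $e(U)=\pm c_{\rm top}(U_\C/F^1)$. The flat Hermitian form is
non-degenerate on $F^1$, with orthogonal complement $\overline{F^1}$. The
connection induced on $U_\C/F^1\cong\overline{F^1}$ has curvature
$\pm\beta\wedge\beta^*$, where $\beta$ is the second fundamental form of $F^1$.
By Griffiths transversality, $\beta$ takes values in $H^{0,1}$. Hence the
determinant of the curvature vanishes unless $\overline{F^1}=H^{0,1}$.
Therefore each $U$ has weight one, and so does $V_0$. Moreover
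$e(V)=\pm c_n(F)$, and $c_n(F)\geq0$ because $F$ is nef.

It remains to prove non-degeneracy. In a unitary frame of $F$, write $\varphi$
as a matrix of $(1,0)$-forms $\varphi_{ia}$. The class $c_n(F)$ is represented
by a constant multiple of
$$\det\Big(\sum_a\varphi_{ia}\wedge\overline{\varphi_{ja}}\Big)_{i,j}
=\pm\sum_{a_1,\dots,a_n}\varphi_{1a_1}\wedge\dots\wedge\varphi_{na_n}\wedge
\overline{\Big(\sum_{\tau\in S_n}\varphi_{1a_{\tau(1)}}\wedge\dots\wedge
\varphi_{na_{\tau(n)}}\Big)}.$$
The inner sums are the coefficients of the polarization of the polynomial
$v\mapsto\bigwedge_i\big(\sum_a\varphi_{ia}v_a\big)$. This polynomial is the
determinant of $u\mapsto\varphi_u(v,\cdot)$. If it vanished at every point of
$X$, we would have $c_n(F)=0$.
\end{proof}

The non-degeneracy condition has been studied in \cite{ACZ20,Gao20}, in
connection with the Betti map of an abelian scheme.

\section{Monodromy and non-vanishing of the resultant}\label{sec:res}

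In this section $X$ is a projective manifold of any dimension. We let $\V$ be
the complexification of a polarized real variation of weight one and rank $2m$.
We assume that its Higgs field is non-degenerate, and that its algebraic
monodromy group $G\subset\GL(\V_o)$ at a base point $o$ is connected. We do not
assume that the monodromy is discrete. The bundles $\V$ and $F$, the connection
and the form $Q$ are algebraic, by GAGA.

Let $v$ be the tautological section of $\V$ over the total space of $F$.
Parallel transport turns $v$ into a holomorphic map $\Phi$ from the universal
cover of this total space to $\V_o$, with $d\Phi=\nabla v$. On vertical vectors
$\nabla v$ is the inclusion $F\subset\V$. Modulo $F$, it is the map
$u\mapsto\varphi_u(v,\cdot)$. We draw two conclusions. First, by
non-degeneracy, $\Phi$ is a submersion at some point. Second, since $F$ is
Lagrangian,
\begin{equation}\label{eq:liouville}
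Q(\nabla v,v)=q(v),
\end{equation}
where the covector $q(v)$ on $X$ is pulled back to the total space of $F$.

\begin{proposition}\label{prop:monodromy}
There is a $Q$-orthogonal decomposition $\V=\bigoplus\V_i$ into real
sub-variations such that $G=\prod\Sp(\V_{i,o})$.
\end{proposition}

\begin{proof}
The group $G$ is reductive, since $\V$ is semisimple. Let $f$ be an invariant
polynomial on $\V_o$, homogeneous of degree $d>0$. It defines a flat section of
$S^d\V^*$. We claim that $f=0$. By the theorem of the fixed part, we may assume
that $f$ is bihomogeneous on $F_x\oplus\overline{F_x}$, of a bidegree
$(a,d-a)$ independent of $x$. If $a<d$, then $f$ vanishes on every $F_x$. So it
vanishes on the image of $\Phi$, which has non-empty interior. If $a=d$, then
$f$ vanishes on every $\overline{F_x}$, and the conjugate argument applies.

Lemma \ref{lem:inv} now gives the decomposition and the group. The $\V_i$ are
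self-dual and pairwise non-isomorphic, hence $Q$-orthogonal. The algebra of
flat endomorphisms of $\V$ is a product of copies of $\C$. It is graded by
Hodge type and has no nilpotent elements, so it is of type $(0,0)$. Thus each
$\V_i$ is a sub-variation. Then $Q$ pairs $\V_i$ non-trivially with
$\overline{\V_i}$, which forces $\overline{\V_i}=\V_i$.
\end{proof}

The main result of this section is the following.

\begin{theorem}\label{th:regular}
The Higgs field $\varphi$ is regular at the general point of $X$.
\end{theorem}

If it is not, the zeros of $q$ develop onto an isotropic submanifold of $\V_o$.
We will show that this submanifold has no infinitesimal symmetry, and deduce
that the period map is constant on the fibres of the developing map. The use of
algebraic subvarieties of the frame bundle follows the proof of the
Ax--Schanuel theorem in \cite{BCFN21}, but we will not need that theorem.

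\begin{proof}
The set of points where $\varphi$ is not regular is Zariski closed. Suppose
that it is all of $X$. Then there is an irreducible cone
$W\subset q^{-1}(0)$ which dominates $X$ and is not the zero section. Write
$v=\sum v_i$ according to Proposition \ref{prop:monodromy}, and discard the
summands $\V_i$ for which $v_i$ vanishes identically on $W$. The sum of the
remaining ones satisfies the assumptions of this section, and we call it $\V$
again.

Replace $W$ by a dense Zariski open subset, stable under scaling, on which $W$
is smooth, every $v_i$ is non-zero, and $\nabla v:TW\to\V$ has constant rank
$k$. Since $W$ dominates $X$, the image of $\pi_1(W)$ in $\pi_1(X)$ has finite
index. As $G$ is connected, the monodromy of $\V$ on $W$ is Zariski dense in
$G$. From now on $\Phi$ is defined on the universal cover $\widetilde W$. By
\eqref{eq:liouville}, the form $Q(d\Phi,\Phi)$ vanishes. So does its
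differential, and hence the image of $d\Phi$ is isotropic at every point. In
particular,
\begin{equation}\label{eq:k}
k\leq m .
\end{equation}

\emph{Step 1: there are no infinitesimal symmetries.} Consider
$$\lieh=\{\xi\in\lieg\;:\;\xi\,\Phi(w)\in\im d\Phi_w\ \text{ for all }
w\in\widetilde W\}.$$
By equivariance of $\Phi$, this subspace is invariant under the monodromy. It
is therefore an ideal of $\lieg=\bigoplus\mathfrak{sp}(\V_{i,o})$. If it
contained $\mathfrak{sp}(\V_{i,o})$, then $\im d\Phi_w$ would contain
$\V_{i,o}$, because $v_i\neq0$. This is impossible for an isotropic subspace,
so $\lieh=0$. Moreover $d\Phi$ has constant rank and $\widetilde W$ is
connected. So, by analytic continuation, an element $\xi$ which satisfies the
condition on a non-empty open set already lies in $\lieh$.

\emph{Step 2: an algebraic set of frames.} Let $P\to W$ be the bundle of
symplectic isomorphisms $p:\V_o\to\V_w$ which respect the decomposition. It is
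an algebraic principal $G$-bundle with an algebraic flat connection. A frame
$p$ over $w$ extends to a horizontal section $\tilde p$ near $w$. Set
$\Phi_p=\tilde p^{-1}(v)$. This is a local branch of $\Phi$ composed with an
element of $G$, so it has constant rank $k$. Its image is a germ $M_p$ of
$k$-dimensional submanifold of $\V_o$ at the point $\Phi_p(w)$. By Step 1, no
non-zero element of $\lieg$ is tangent to $M_p$.

The derivatives of $\Phi_p$ at $w$ are obtained by applying $p^{-1}$ to the
iterated covariant derivatives of $v$. Writing $M_p$ as a graph over a
coordinate subspace, we see that its $r$-jet depends algebraically on $p$, for
every $r$. Two germs coincide when all their jets do. So, for a fixed frame
$p_0$ over a point $w_0$, the set
$$\Sigma=\{p\in P\;:\;M_p=M_{p_0}\}$$
is Zariski closed. Let $Y$ be the germ at $w_0$ of the fibre of $\Phi_{p_0}$.
It is smooth, of codimension $k$ in $W$. By the constant rank theorem,
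$\tilde p_0(Y)\subset\Sigma$. Let $\Sigma_0$ be an irreducible component of
$\Sigma$ which contains this germ.

\emph{Step 3: $\Sigma$ is horizontal.} Let $p(t)$ be a holomorphic arc in
$\Sigma$, over an arc $w(t)$, and put $p=p(0)$. Write
$p(t)=\tilde p(w(t))\circ g(t)$, with $g(t)\in G$ and $g(0)=1$. Then
$\Phi_{p(t)}=g(t)^{-1}\Phi_p$ near $w(t)$.

Represent $M_p$ by a submanifold $M$ of a small ball centred at
$y=\Phi_p(w(0))$, defined by holomorphic equations on the ball. The equality
$M_{p(t)}=M_p$ says that $g(t)$ carries the germ of $M$ at $y$ onto the germ of
$M$ at $\Phi_p(w(t))$. Let $M'$ be a small connected neighbourhood of $y$ in
$M$. For small $t$, the manifold $g(t)M'$ lies in the ball. The equations of
$M$ vanish on an open part of it, hence on all of it. So $g(t)M'\subset M$, and
$g'(0)$ is tangent to $M_p$. Therefore $g'(0)=0$, which means that $p'(0)$ is
horizontal.

\emph{Step 4: conclusion.} The smooth locus of $\Sigma_0$ is connected, so by
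Step 3 it lies in one horizontal leaf of $P$. Consider the algebraic map
$p\mapsto p^{-1}(F)$ from $P$ to the Lagrangian Grassmannian of $\V_o$. On a
horizontal leaf it is the period map, so it takes values in a translate of the
Siegel space. This is a bounded domain in an affine chart. A bounded regular
function on an irreducible variety is constant, so our map is constant on
$\Sigma_0$. Thus the period map is constant along $Y$.

The period map is also constant along the orbit of $w_0$ under scaling. This
orbit is not tangent to $Y$, since $\Phi_{p_0}(w_0)\neq0$. By \eqref{eq:k}, the
period map on $W$ has rank at most $k-1\leq m-1$ at $w_0$. The point $w_0$ is
arbitrary and $W$ dominates $X$. So $\varphi:TX\to S^2F^*$ has rank at most
$m-1$ everywhere. This contradicts non-degeneracy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:structure}]
Propositions \ref{prop:deform} and \ref{prop:weight} give the variation of
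weight one, and Proposition \ref{prop:monodromy} gives (1). Statement (2)
follows from Theorem \ref{th:regular} and \eqref{eq:res}. Since $\varphi$ is
non-degenerate and $\dim X=\rk F$, it is generically injective. So $\det F$ is
nef with positive top self-intersection, hence big. By (2), $K$ is big on the
cover, and therefore on $X$.
\end{proof}

\section{The Milnor--Wood inequality}\label{sec:MW}

In this section $X$ is a projective manifold of dimension $n$, and $V$ is a
flat oriented bundle of rank $2n$ with $e(V)\neq0$. Theorem \ref{th:structure}
rules out case (e) of Theorem \ref{th:MW}. Both sides of the inequality are
multiplicative in finite \'etale covers, and $c_n(\Omega_X)=(-1)^n\chi(X)$. So
it is enough to prove
\begin{equation}\label{eq:goal}
c_n(\Omega_X)\geq2^n\,c_n(F)
\end{equation}
on the cover given by Proposition \ref{prop:weight}. If $\Omega_X$ is nef, this
follows at once from Theorem \ref{th:regular} and Lemma \ref{lem:cones}(2)
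applied to $q$. In the other cases we first modify $\Omega_X$.

\subsection{Semipositive morphisms}

Let $\alpha:N\to\Omega_X$ be a morphism of vector bundles, and let
$\nu:Y\to X$ be a morphism from a projective manifold. After a modification of
$Y$, the image sheaf of $\nu^*\alpha$ is locally free. Indeed, it suffices to
resolve the rational map to the Grassmannian of quotients of $\nu^*N$.

\begin{definition}
We say that $\alpha$ is \textbf{semipositive} if, for every such $\nu$, the
image sheaf of $\nu^*\alpha$ is nef whenever it is locally free. We say that
$\alpha$ is \textbf{large} if, for every irreducible subvariety $S\subset X$,
its rank at the general point of $S$ is at least $\dim S$.
\end{definition}

Both properties are preserved by finite \'etale covers. If $N$ is nef, then
$\alpha$ is semipositive. A sum $N_1\oplus N_2\to\Omega_X$ of semipositive
morphisms is semipositive, since on a common modification its image is a
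quotient of the sum of the two images.

\begin{lemma}\label{lem:large}
In cases (a), (b) and (c) of Theorem \ref{th:MW}, there is a large semipositive
morphism $\alpha:N\to\Omega_X$.
\end{lemma}

\begin{proof}
In case (a), let $f:X\to X'$ be the finite morphism, and take the natural map
$f^*\Omega_{X'}\to\Omega_X$. Its source is nef. It is large because $f$ is
generically an immersion on every subvariety.

Now let $(E,\psi)$ be the Higgs bundle of any polarized complex variation on
$X$, and let $\alpha$ be the transpose of $\psi:TX\to\End E$. Suppose that the
image $B$ of $\nu^*\alpha$ is locally free. Then $B^*$ is a subbundle of
$\nu^*\End E$ which is generically equal to $\psi(\nu^*TX)$. Since the $\psi_u$
commute, $B^*$ is killed by the Higgs field of $\nu^*\End E$. So $B$ is nef, by
\eqref{eq:curv}, and $\alpha$ is semipositive. It is large as soon as $\psi$ is
generically injective on $TS$ for every subvariety $S$. This holds in case (b).

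In case (c), take the variation $V_0\otimes\C$ of Proposition
\ref{prop:deform}, which is defined on $X$ itself. Its Higgs field is
generically injective, by Proposition \ref{prop:weight}. So the line bundle
$\Lambda$ is nef with $\Lambda^n>0$. As the Picard number is one, $\Lambda$ is
ample. Hence $\Lambda^{\dim S}\cdot S>0$ for every $S$, and $\alpha$ is large.
\end{proof}

The next lemma is an elementary form of the argument with conormal cones used
in \cite{LMW21,AW21} to find the sign of the Euler characteristic.

\begin{lemma}\label{lem:nash}
Let $\alpha:N\to\Omega_X$ be large and semipositive. Let $\nu:\hat X\to X$ be a
smooth modification on which the image $B$ of $\nu^*\alpha$ is locally free.
Then $B$ is nef of rank $n$, and $c_n(\Omega_X)\geq c_n(B)$.
\end{lemma}

\begin{proof}
The first assertion follows from the definitions. Let $Z\subset N$ be the zero
scheme of $\alpha$. Let $Z_j$ be an irreducible component of $Z$, with image
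$S_j\subset X$, and let $r_j$ be the rank of $\alpha$ at the general point of
$S_j$. Since $Z$ is locally cut out by $n$ equations and $\alpha$ is large,
$$\rk N\leq\dim Z_j\leq\dim S_j+\rk N-r_j\leq\rk N .$$
So $r_j=\dim S_j$, and $Z_j$ is the closure of the bundle $\ker\alpha$ over a
dense open subset of $S_j$. By Lemma \ref{lem:cones}(1),
$$c_n(\Omega_X)=\sum_jm_j\,z(Z_j,N),\qquad m_j\geq1 .$$

On a smooth modification $\hat S_j$ of $S_j$, the image $B_j$ of $\alpha$ is a
nef bundle of rank $\dim S_j$. The kernel of $N\to B_j$ is a subbundle, which
maps properly and birationally onto $Z_j$. Hence
$z(Z_j,N)=c_{\dim S_j}(B_j)\geq0$. One component has $S_j=X$, and for this one
we may take $\hat S_j=\hat X$ and $B_j=B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:MW} in cases (a), (b) and (c)]
Pull back the morphism of Lemma \ref{lem:large} to the cover, and add to it the
transpose $S^2F\to\Omega_X$ of $\varphi$. Since $S^2F$ is nef, the sum
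$N\oplus S^2F\to\Omega_X$ is large and semipositive. Let $\hat X$ and $B$ be
as in Lemma \ref{lem:nash} for this sum. The quadratic map $q$ factors as
$$\nu^*F\longrightarrow\nu^*S^2F\longrightarrow B\longrightarrow\nu^*\Omega_X,$$
where the first arrow is $v\mapsto v^2$. By Theorem \ref{th:regular}, the
resulting map $\nu^*F\to B$ vanishes only at the origin of the general fibre.
Both bundles are nef. Lemmas \ref{lem:nash} and \ref{lem:cones}(2) give
$$c_n(\Omega_X)\geq c_n(B)\geq2^n\,c_n(F),$$
which is \eqref{eq:goal}.
\end{proof}

\subsection{Surfaces}

\begin{proof}[Proof of Theorem \ref{th:MW} in case (d)]
By Theorem \ref{th:structure}, $X$ is of general type. Contracting a
$(-1)$-curve does not change $\pi_1(X)$ or $e(V)$, and it decreases $\chi(X)$.
So it is enough to prove $\chi(X)\geq4|e(V)|$ when $K$ is nef. This property
passes to the \'etale cover, on which we now work.

Let $D$ be the largest effective divisor along which $\varphi$ vanishes. Then
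$q$ defines a quadratic map $F\to\Omega_X(-D)$, which vanishes on only finitely
many whole fibres. By Theorem \ref{th:regular}, it vanishes only at the origin
of the general fibre. Its zero scheme therefore has dimension at most two.
Lemma \ref{lem:cones}(2) gives
$$c_2(\Omega_X)-K\cdot D+D^2=c_2\big(\Omega_X(-D)\big)\geq4\,c_2(F).$$
The curvature form of $\Lambda=\det F$ vanishes along $D$, so
$\Lambda\cdot D=0$. Since $\Lambda^2>0$, the Hodge index theorem gives
$D^2\leq0$. Finally $K\cdot D\geq0$, because $K$ is nef. This proves
\eqref{eq:goal}.
\end{proof}

For $n=1$, the argument of this section recovers the inequality of
\cite{Mil58}. For quotients of the polydisc by cocompact lattices of
holomorphic automorphisms, Theorem \ref{th:MW} was proved in \cite{BG11} using
bounded cohomology. To see that the constant is optimal, let $X$ be a product
of curves of genera $g_i\geq2$. Let $V$ be the sum of the flat plane bundles
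defined by lifts to $\mathrm{SL}(2,\R)$ of their uniformizing representations.
Then $|e(V)|=\prod(g_i-1)$, while $|\chi(X)|=2^n\prod(g_i-1)$.

\section{Flat tangent bundles and Chern's conjecture}\label{sec:chern}

\begin{proof}[Proof of Theorem \ref{th:chern}]
Let $X$ be the complex manifold in the statement, and $n$ its complex
dimension. Pulling back $TM$ by a homotopy equivalence gives a flat oriented
bundle $V$ of rank $2n$ over $X$, with $|e(V)|=|\chi(M)|=|\chi(X)|$. If $X$ is
as in Theorem \ref{th:MW}, we obtain $|\chi(X)|\leq2^{-n}|\chi(X)|$, and so
$\chi(X)=0$. This proves (3), and it proves (1) and (2) when $X$ is projective.

Let $X$ be a compact complex surface which is not projective. Then
$c_1^2(X)\leq0$, and $c_2(X)\geq0$ by the Enriques--Kodaira classification
\cite[Chapters IV and VI]{BHPV04}. Since $TM$ is flat, its first real
Pontryagin class vanishes. So $M$, and therefore $X$, has signature zero. This
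means that $c_1^2(X)=2c_2(X)$, and hence $\chi(X)=c_2(X)=0$.

Finally, let $X$ be a compact K\"ahler manifold with $\Omega_X$ nef. By
\cite[Corollary 2.6]{DPS94}, we have $0\leq c_n(\Omega_X)\leq K^n$. If
$\chi(X)\neq0$, then $K$ is nef with $K^n>0$, hence big \cite{DP04}. Then $X$
is Moishezon and K\"ahler, so it is projective, and this case has already been
excluded.
\end{proof}

When $M$ has a non-zero real Pontryagin class, Chern--Weil theory already
excludes a flat connection. The content of Theorem \ref{th:chern} lies in the
other manifolds, for instance in the surfaces of general type with
$c_1^2=2c_2$ which are not covered by the bidisc. The theorem also shows that
the four-dimensional examples of \cite{Smi77} are not homotopy equivalent to
complex surfaces.

\end{document}
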